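\documentclass{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float,algorithm,hyperref}
\usepackage[noend]{algpseudocode}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\textsc{opt}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\av}[1]{|#1|_{\mathrm{av}}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\est}{est}
\DeclareMathOperator{\val}{Value}
\DeclareMathOperator{\nval}{NoisyValue}

\title{Deterministic Clustering in Dynamic Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much memory is needed to cluster, without randomness, a stream of insertions and deletions of points of $[\Delta]^d$. We give a deterministic linear sketch that yields a $(1\pm\alpha)$-coreset for $k$-means or $k$-median. Its size is polynomial in $d$ and $\log\Delta$, and its dependence on $k$ is $k^{O(\alpha^{-2}\log(1/\alpha))}$. We also prove that this exponent is essentially optimal: for every $\delta>0$, a deterministic $(1+\alpha)$-approximation needs $k^{\Omega(\alpha^{-2+\delta})}$ bits, while randomized algorithms need memory only nearly linear in $k$. The sketch is built on a data-independent decomposition that was designed for private clustering.
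\end{abstract}

\section{Introduction}

Large datasets change over time and often do not fit in memory. Indyk~\cite{Ind04} modeled this by \emph{dynamic geometric streams}: points of a grid are inserted and deleted, and an algorithm sees each update once and keeps a small summary. Clustering is a central problem in this model. For $k$-median and $k$-means, a $(1+\alpha)$-approximation can be maintained with memory nearly linear in $k$ and polynomial in the dimension~\cite{BFLSY17,HSYZ18}.

These algorithms are randomized, and their analysis requires the stream to be independent of their coins. This fails when updates react to earlier outputs, or when the memory of the algorithm can be observed. A deterministic algorithm needs no such assumption and never errs. The power of randomness in clustering sketches was raised as a question by Feldman~\cite{Fel20}. For static data, Cohen-Addad, Saulpic and Schwiegelshohn~\cite{CSS23} showed that deterministic sketches can be almost as small as randomized ones, and merge-and-reduce~\cite{HM04} carries this over to insertion-only streams.

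Deletions are a different matter. To our knowledge, no deterministic $(1+\alpha)$-approximation with memory polynomial in the dimension was known, and no lower bound separated deterministic from randomized algorithms. Determinism is often fatal in streaming, even for counting distinct elements~\cite{AMS99}. This paper answers the following question.

\begin{center}
\fbox{How much memory does deterministic clustering need when points can be deleted?}
\end{center}

\subsection{Our Results.}

The stream inserts and deletes points of $[\Delta]^d=\{1,\dots,\Delta\}^d$. Only points that are present can be deleted, and the current multiset $P$ never has more than $n$ points. The cost of a set $C\subset\R^d$ of at most $k$ centers is $\cost(P,C)=\sum_{x\in P}\dist(x,C)^z$, with $z=1$ for $k$-median and $z=2$ for $k$-means. An \emph{$\alpha$-coreset} is a positively weighted set $\calS\subset\R^d$ such that $\cost(\calS,C)\in(1\pm\alpha)\cost(P,C)$ for every such $C$.

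\begin{theorem}\label{thm:ub}
Let $z\in\{1,2\}$ and $\alpha\in(0,1/2]$. There is a deterministic one-pass algorithm that uses
\[(k/\alpha)^{O(\alpha^{-2}\log(1/\alpha))}\cdot\poly(d,\log\Delta)\cdot\log n\]
bits and can output an $\alpha$-coreset of $P$ at any time. Its update and query times are polynomial in this bound.
\end{theorem}

The degree of $\poly(d,\log\Delta)$ does not depend on $\alpha$. Solving the problem on the coreset gives a $(1+O(\alpha))$-approximation. The memory is an explicit linear function of $P$, so the guarantee holds for streams of any length, against an adversary who sees everything.

The exponent of $k$ is not an artifact of the method, even if one only asks for a solution.

\begin{theorem}\label{thm:lb}
For every $\delta\in(0,1)$ there is $c>0$ such that the following holds for $z\in\{1,2\}$, $\alpha\le c$ and $k\ge\alpha^{-1/c}$. Every deterministic one-pass algorithm that outputs a $(1+\alpha)$-approximate solution at the end of the stream uses at least
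\[k^{c\,\alpha^{-2+\delta}}\]
bits. This holds already for $d\le k$, $\Delta=O(k)$ and streams of length $k^{O(\alpha^{-2})}$.
\end{theorem}

The optimal exponent of $k$ is therefore $\alpha^{-2\pm o(1)}$ as $\alpha\to0$. In particular, no deterministic algorithm has memory $f(\alpha)\cdot\poly(k,d,\log(n\Delta))$, for any function $f$. Such a bound is achievable as soon as one allows randomness or forbids deletions.

\subsection{Previous Works and Their Limits.}

\begin{table}[H]
\centering
\caption{Memory for a $(1+\alpha)$-approximation, up to factors polylogarithmic in $n\Delta$.}
\begin{tabular}{|l|c|c|c|}
\hline
 & Deterministic & Deletions & Memory\\
\hline
Merge-and-reduce~\cite{HM04,CSS23} & yes & no & $\poly(k,d,1/\alpha)$\\
Frahling and Sohler~\cite{FS05} & no & yes & $\poly(k)\cdot\alpha^{-O(d)}$\\
Braverman et al.~\cite{BFLSY17}, Hu et al.~\cite{HSYZ18} & no & yes & $\tilde O(k)\cdot\poly(d,1/\alpha)$\\
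\hline
Theorem~\ref{thm:ub} & yes & yes & $(k/\alpha)^{O(\alpha^{-2}\log(1/\alpha))}\poly(d)$\\
Theorem~\ref{thm:lb} (lower bound) & yes & yes & $k^{\Omega(\alpha^{-2+\delta})}$\\
\hline
\end{tabular}
\end{table}

Two obstacles stand between the known algorithms and a deterministic one.

(1) The high-dimensional algorithms sample points, and a sample cannot be fixed in advance: the stream may delete exactly the sampled points. Methods that count points in grid cells~\cite{FS05,IP11} avoid this, at a price exponential in $d$. Dimension reduction~\cite{MMR19} would remove that price, but any fixed projection has a kernel in which the data can hide.

(2) There are too many cells to store, so they must share counters. A deterministic algorithm cannot avoid collisions, and a single distant point that collides with a small cell can ruin the estimate of its mean.

On the lower-bound side, general reductions turn streaming algorithms into linear sketches~\cite{Gan08,LNW14}, recently even for streams of polynomial length~\cite{JLY26}. Our Lemma~\ref{lem:collide} is a short direct argument in that spirit, specific to deterministic algorithms.

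\textbf{Parallel work.} Very recently, Guo et al.~\cite{Guo26} studied clustering in dynamic streams against an adaptive adversary. According to their account, the only earlier algorithm in that model was an $O(d\log\Delta)$-approximation for $k$-median. That model lets the algorithm keep secret random bits, which can be very powerful~\cite{GLWYZ26}. Theorem~\ref{thm:lb} does not apply there, and we do not claim to improve their bounds in that model.

\subsection*{Our Techniques.}

The main idea comes from the work of Dupr\'e la Tour, Henzinger and Saulpic~\cite{DHS23} on private clustering under continual observation. They project to dimension $O(\log k)$ and fix, independently of the data, a hierarchy of cells such that every solution is described by $k^{O(1)}$ of them. Each cell stores the number of its points, their sum and the sum of their squared norms, all in the \emph{original} coordinates. Decisions depend only on noisy values of the cells, in the style of Mettu and Plaxton~\cite{MP03}. In their work the noise is added for privacy. Here it comes from hash collisions.

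For obstacle (1), we run this scheme for every map in an explicit polynomial-size family. We never try to identify a good map. For a given point and a given set of centers, most maps preserve all $k$ distances. We show that, as a result, the \emph{average} of the summaries is a coreset.

For obstacle (2), we refine each cell by a coarse partition of the original space, and store points relative to a nearby anchor. A collision then looks exactly like a \emph{phantom} point close to the cell. There are few phantoms, and we analyze them as points on which the projection failed.

For the lower bound, we show that an $S$-bit algorithm can only remember about $S$ directions in the space of multiplicity vectors. We then turn Sherstov's constant-width DNF formulas of nearly linear approximate degree~\cite{She22} into many almost orthogonal directions, each of which changes the best clustering.

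\subsection*{Organization of the paper}
Section~\ref{sec:dec} defines the decomposition, Section~\ref{sec:sketch} the sketch, and Section~\ref{sec:core} proves Theorem~\ref{thm:ub}. Section~\ref{sec:lb} proves Theorem~\ref{thm:lb} and can be read on its own. The proofs of the lemmas are in the Appendix.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean norm, and $\av{y}=\|y\|/\sqrt m$ for $y\in\R^m$. The optimal cost is $\opt$. Sets of centers have at most $k$ points, and $O(\cdot)$ hides absolute constants unless stated otherwise. We often use $(a+b)^z\le2(a^z+b^z)$.

\subsection{Explicit Norm Estimators}

The first tool is the sketch of Alon, Matias and Szegedy~\cite{AMS99}, amplified by an expander walk.

\begin{lemma}\label{lem:est}
For $\gamma,\delta\in(0,1/2]$ there are $m=O(\gamma^{-2}\log(1/\delta))$, a function $\est:\R^m\to\R_{\ge0}$, and an explicit list of $\poly(d/(\gamma\delta))$ linear maps $\pi:\R^d\to\R^m$ such that, for every $v\in\R^d$ and $\pi$ uniform in the list:
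\begin{enumerate}
\item[(a)] $\est(\pi v)\in(1\pm\gamma)\|v\|$ with probability at least $1-\delta$;
\item[(b)] $|\est(y)-\est(y')|\le\|y-y'\|_\infty$ for all $y,y'$;
\item[(c)] $\E\av{\pi v}^4\le3\|v\|^4$, and $\|\pi v\|_\infty\le\sqrt d\,\|v\|$ always.
\end{enumerate}
\end{lemma}

\subsection{Coarse Rounding}

The second tool is a nested form of consistent hashing~\cite{CJKVY22}, based on Chan's diagonal shifts~\cite{Cha98}. Let $R=512\,d(d+1)^2$.

\begin{lemma}\label{lem:coarse}
For every power of two $r\ge1/4$ there is an explicit map $h_r:\Z^d\to\Z^d$ such that (a) $\|h_r(x)-x\|\le Rr/2$, (b) $h_r(x)$ determines $h_{2r}(x)$, and (c) $h_r$ takes at most $d+1$ values on any ball of radius $2r$.
\end{lemma}

\section{A Fixed Decomposition}\label{sec:dec}

We use two projections. The first is crude but very reliable. The second is accurate, and its dimension does not depend on $d$.

Let $\calF_1$ be the list of Lemma~\ref{lem:est} for $(\gamma,\delta)=(1/2,\alpha^4/(kR^8))$, and $\calF_2$ the list for $(\alpha,\alpha^4/k)$. Let $m_0=\lceil2\alpha^{-2}\ln(2k/\alpha)\rceil$. In the \emph{low-dimensional case} $d<m_0$, we replace $\calF_2$ by the single map $x\mapsto\sqrt d\,x$ with $\est=\av{\cdot}$, which also satisfies (a)--(c). The target dimensions are $m_1=O(\log(kd/\alpha))$ and $m_2=O(\alpha^{-2}\log(k/\alpha))$. Everything below is defined for each pair $\pi=(\pi_1,\pi_2)\in\calF=\calF_1\times\calF_2$.

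\paragraph{Names.} Let $L$ be the least integer with $2^{L-3}\ge d\Delta/\alpha$, and let $r_\ell=2^{L-3-\ell}$ for $0\le\ell\le L$. The \emph{labels} of $x\in[\Delta]^d$ are
\[\lambda_\ell(x)=\Big(h_{r_\ell}(x),\ \big\lfloor\pi_1x/r_\ell\big\rfloor,\ \big\lfloor\pi_2x/(\alpha r_\ell)\big\rfloor\Big)\quad(1\le\ell<L),\qquad\lambda_L(x)=(x).\]
Each label determines the previous ones. Its first component is its \emph{anchor}. We write every label with exactly $b=O((d+m_1+m_2)\log(d\Delta/\alpha))$ bits, anchor first, and with at least one padding bit at the end. The \emph{name} of $x$ is the string $\lambda_1(x)\cdots\lambda_L(x)$, of length $D=bL$.

\paragraph{Nodes.} A \emph{node} $v$ is a binary string of length $t\le D$, its \emph{depth}. Nodes form a binary tree, and those of depth $D$ are the \emph{bottom} nodes. The multiset $P_v$ consists of the points of $P$ whose name starts with $v$. The \emph{scale} of $v$ is $r_v=r_{\lfloor t/b\rfloor}$. The anchor $a_v$ is that of the last complete label in $v$, or $0$ if there is none. Because of the padding bit, $a_v$ can already be read from the parent of $v$. The definitions, and Lemma~\ref{lem:est}(c) when $t<b$, give:
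\begin{enumerate}
\item[(P1)] Every point of $P_v$, and every point of the parent of $v$, is within $Rr_v/2$ of $a_v$. If $v$ is a bottom node, these points equal $a_v$.
\item[(P2)] If $x,y\in P_v$, then $\|\pi_1(x-y)\|_\infty\le r_v$ and $\|\pi_2(x-y)\|_\infty\le\alpha r_v$.
\end{enumerate}
As in~\cite{MP03,DHS23}, the \emph{value} of a node is $\val(v)=|P_v|\,r_v^z$.

For the analysis, fix an optimal solution $C^*$. For $x\in P$ with nearest center $c^*\in C^*$, let
\[e(x)=\max\big\{\|x-c^*\|,\ \av{\pi_1(x-c^*)},\ \av{\pi_2(x-c^*)}\big\}.\]
By Lemma~\ref{lem:est}(c),
\begin{equation}\label{eq:e}
\E_\pi\,e(x)^4\le7\dist(x,C^*)^4,\qquad\text{and}\qquad\sum_{x\in P}e(x)^z\le d\cdot\opt\ \text{ for every }\pi.
\end{equation}
A non-bottom node $v$ is \emph{near} if some $x\in P_v$ has $e(x)\le r_v$, and \emph{far} otherwise.

\begin{lemma}\label{lem:near}
At each depth there are at most $K:=k(d+1)15^{m_1}(15/\alpha)^{m_2}$ near nodes.
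\end{lemma}

Note that $K=(k/\alpha)^{O(\alpha^{-2}\log(1/\alpha))}\poly(d)$.

\section{Recovering the Valuable Nodes from a Linear Sketch}\label{sec:sketch}

Set
\[\beta=\frac{\alpha^2}{R^4},\qquad M=\Big\lceil\frac{3dKD^2}{\beta}\Big\rceil,\qquad\eta=\frac{\beta}{48R^2M},\]
and let $q$ be the smallest prime that is at least $6DM/\eta$.

\paragraph{The sketch.} We use deterministic Count-Min tables in the manner of~\cite{GM07,NNW14}. For a node $v$, let $p_v$ be the polynomial over $\mathbb F_q$ whose coefficients are the bits of $v$. For each $\pi$, each depth $t$ and each $i,j\in\mathbb F_q$, we keep a bucket $(t,i,j)$ of $d+2$ integers. When $x$ is inserted, we do the following for every prefix $v$ of its name and every $i\in\mathbb F_q$: add
\[\big(1,\ x-a_v,\ \|x-a_v\|^2\big)\]
to the bucket $(t,i,p_v(i))$, where $t$ is the depth of $v$. A deletion subtracts the same vectors.

\paragraph{Queries and phantoms.} To query a node $v$ of depth $t$, we read the bucket $(t,i,p_v(i))$ with the smallest first entry. It contains all of $P_v$, and possibly points $y$ of other nodes $v'$ of depth $t$. Such a point contributes exactly what the \emph{phantom} $a_v+(y-a_{v'})$ would contribute as a member of $v$. Let $F_v$ be the multiset of phantoms and $X_v=P_v\uplus F_v$. The bucket gives the exact size, mean and variance of $X_v$. By (P1), all of $X_v$ lies within $Rr_v/2$ of $a_v$, and equals $a_v$ if $v$ is a bottom node. We define $\nval(v)=|X_v|\,r_v^z\ge\val(v)$.

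\begin{lemma}\label{lem:hash}
If at most $3M$ nodes of depth $t$ together contain all but $W$ points of $P$, then $|F_v|\le\eta W/(3M)$ for every node $v$ of depth $t$.
\end{lemma}

Algorithm~\ref{alg} splits nodes of large noisy value, as in the heavy-cell construction of~\cite{FS05}. It then summarizes each leaf by its mean and variance, as in~\cite{FSS20,SW18}. To obtain a genuine point set in $\R^d$, it represents the variance by a small cube.

\begin{algorithm}[H]
\caption{\textsc{Decode}$(\pi)$}\label{alg}
\begin{algorithmic}[1]
\State For $\tau\ge0$, let $T(\tau)$ be the tree grown from the root by splitting non-bottom leaves $v$ with $\nval(v)>\tau$ until none remains.
\State Let $\tau_\pi$ be the least $\tau$ such that $T(\tau)$ has at most $M$ internal nodes.
\For{each leaf $v$ of $T(\tau_\pi)$ with $X_v\ne\emptyset$}
\State Let $\mu$ be the mean of $X_v$, and $\sigma^2$ the average of $\|y-\mu\|^2$ over $y\in X_v$.
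\If{$d<m_0$} let $\calS_v$ be the point $\mu$ with weight $|X_v|$.
\Else\ let $\calS_v$ spread weight $|X_v|$ evenly on the points $\mu+\sigma u$, $u\in\{\pm m_0^{-1/2}\}^{m_0}\times\{0\}^{d-m_0}$.
\EndIf
\EndFor
\State \textbf{Output:} $\calS^\pi=\bigcup_v\calS_v$.
\end{algorithmic}
\end{algorithm}

Noisy values of non-bottom nodes are multiples of $1/16$ and at most $nr_0^z$. So $\tau_\pi$ is found by binary search, stopping each trial after $M+1$ splits. The next lemma says that the threshold is small and that phantoms are negligible for \emph{every} set of centers.

\begin{lemma}\label{lem:tree}
For every $\pi$, we have $\tau_\pi\le\beta\,\opt/(KD)$. Moreover, for every set of centers $C$,
\[\sum_{v\text{ leaf of }T(\tau_\pi)}\ \sum_{y\in F_v}\big(\dist(y,C)+r_v\big)^z\le\beta\cost(P,C).\]
\end{lemma}

\section{From Leaves to a Coreset: Proof of Theorem~\ref{thm:ub}}\label{sec:core}

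Fix a set of centers $C$. For a given $\pi$, the \emph{distortion} of $x\in P$ is
\[\zeta(x)=\begin{cases}R&\text{if }\est(\pi_1(x-c))\notin(1\pm\frac12)\|x-c\|\text{ for some }c\in C,\\
1&\text{otherwise, if }\est(\pi_2(x-c))\notin(1\pm\alpha)\|x-c\|\text{ for some }c\in C,\\
\alpha&\text{otherwise.}\end{cases}\]
Phantoms have distortion $R$. Let $\xi=\zeta^2(1+\zeta)^2\le4R^4$. For $x\in P$ and $\pi$ uniform in $\calF$, the first two cases have probability at most $\alpha^4/R^8$ and $\alpha^4$. Hence
\begin{equation}\label{eq:xi}
\E_\pi\,\xi(x)^2\le48\alpha^4.
\end{equation}

A leaf may have a large diameter. However, its undistorted points are all at almost the same distance from any given center, and this makes its summary accurate.

\begin{lemma}\label{lem:cell}
For every non-bottom leaf $v$ with $X_v\ne\emptyset$,
\[\big|\cost(\calS_v,C)-\cost(X_v,C)\big|\le2\alpha\cost(X_v,C)+O(1/\alpha)\sum_{y\in X_v}\xi(y)\big(\dist(y,C)+r_v\big)^z.\]
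\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
The output $\calS$ is the union of the sets $\calS^\pi$, with all weights divided by $|\calF|$. Thus $\cost(\calS,C)=\E_\pi\cost(\calS^\pi,C)$.

Fix $\pi$ and sum Lemma~\ref{lem:cell} over the leaves. Bottom leaves have $\sigma=0$, so their summaries represent $X_v$ exactly. We bound two kinds of terms.
\begin{itemize}
\item By Lemma~\ref{lem:tree}, all terms involving phantoms, including their own cost, sum to $O(R^4\beta/\alpha)\cost(P,C)=O(\alpha)\cost(P,C)$.
\item There are at most $KD$ near leaves, each of value at most $\tau_\pi$. The terms $\xi(x)r_v^z/\alpha$ of their points $x\in P$ sum to at most $4R^4\beta\,\opt/\alpha=4\alpha\,\opt$.
\end{itemize}
A point $x\in P$ in a far leaf $v$ has $r_v<e(x)$. Since $\opt\le\cost(P,C)$, we obtain
\[\big|\cost(\calS^\pi,C)-\cost(P,C)\big|\le O(\alpha)\cost(P,C)+O(1/\alpha)\sum_{x\in P}\xi(x)\big(\dist(x,C)^z+e(x)^z\big).\]
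Now average over $\pi$. By Cauchy--Schwarz, \eqref{eq:e} and \eqref{eq:xi}, we have $\E\,\xi(x)=O(\alpha^2)$ and $\E[\xi(x)e(x)^z]=O(\alpha^2)\dist(x,C^*)^z$. Therefore $\cost(\calS,C)\in(1\pm O(\alpha))\cost(P,C)$. The set $\calS$ does not depend on $C$, so it is an $O(\alpha)$-coreset. It remains to divide $\alpha$ by a constant.

The sketch has $|\calF|(D+1)q^2(d+2)$ counters of $O(\log(nd\Delta/\alpha))$ bits. Here $|\calF|=\poly(kd/\alpha)$, and $D,q\le\poly(K,d,\log\Delta,1/\alpha)$. The coreset has at most $|\calF|(M+1)2^{m_0}$ points. This gives the stated space and time bounds. If rational coordinates are wanted, round $\sigma/\sqrt{m_0}$ up by a factor of at most $1+\alpha$. By \eqref{eq:cube} in Appendix~\ref{ap:cell}, this changes costs by a factor $1\pm O(\alpha)$.
\end{proof}

\section{The Exponent Is Necessary: Proof of Theorem~\ref{thm:lb}}\label{sec:lb}

The notation of this section is independent of the previous ones. A nonnegative vector indexed by points is viewed as a weighted point set. We write $\psi^+$ and $\psi^-$ for the positive and negative parts of a vector $\psi$.

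\subsection{Two Streams That Collide}

\begin{lemma}\label{lem:collide}
Let $U$ be a set of $N\ge2$ points. Let $\psi\in\R^U$ be a finitely supported random vector such that $\|\psi\|_1\le1$ and $\E\langle\psi,g\rangle^2\le\kappa\|g\|^2/N$ for all $g\in\R^U$. Let $\eps\in(0,1)$, $T=\lceil81N^8/\eps^2\rceil$ and $m=T/(9N^3)$.

For every deterministic algorithm with $S$ bits of memory, there are a value of $\psi$ and two valid streams of length at most $2TN$ that end in the same memory state, and whose final multisets $V^+,V^-$ satisfy
\[\|V^+/m-\psi^+\|_1+\|V^-/m-\psi^-\|_1\le\sqrt{\kappa(S+1)}+\eps.\]
\end{lemma}

\subsection{A Hard Family of Directions}

The \emph{approximate degree} of $f:\{0,1\}^r\to\{0,1\}$ is the least degree of a real polynomial that is within $1/3$ of $f$ everywhere. We use two published facts.
\begin{itemize}
\item \cite[Theorem 1.1]{She22}: for every $\delta>0$ there are constants $w$ and $c_0>0$ such that, for every $r$, some DNF formula $f$ on $r$ variables of width at most $w$ has approximate degree $t\ge c_0r^{1-\delta/2}$.
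\item Duality (see~\cite{She11}): if $f$ has approximate degree $t\ge1$, there is $\chi:\{0,1\}^r\to\R$ with $\sum_y|\chi(y)|=1$ and $\sum_y\chi(y)f(y)>1/3$ that is orthogonal to all polynomials of degree less than $t$.
\end{itemize}
We lift $\chi$ as in the pattern matrix method~\cite{She11}. Let $U=([Q]\times\{0,1\})^r$ and $N=(2Q)^r$. For $s\in\{0,1\}^{[r]\times[Q]}$ and $u=(a_i,b_i)_{i\le r}\in U$, define
\[y_s(u)=(s_{i,a_i}\oplus b_i)_{i\le r},\qquad\psi_s(u)=Q^{-r}\chi(y_s(u)).\]
For fixed $a$, the map $b\mapsto y_s(u)$ is a bijection. Hence $2\psi_s^+$ and $2\psi_s^-$ are probability distributions under which $a$ is uniform, and $\langle\psi_s,f\circ y_s\rangle>1/3$.

\begin{lemma}\label{lem:spec}
For uniform $s$ and every $g\in\R^U$, we have $\E\langle\psi_s,g\rangle^2\le Q^{-t}\|g\|^2/N$.
\end{lemma}

\subsection{From a Collision to a Bad Solution}

\paragraph{Parameters.} Let $\rho=\lfloor1/(200w\alpha)\rfloor$, $r=\rho^2$, $\Lambda=10\rho$ and $Q=\lfloor k^{1/(2w)}\rfloor$. Let $\eps=c_1\alpha$ for a small absolute constant $c_1$. If the constant $c$ of the theorem is small enough, then $r\ge w$, $t\ge2$, $Q\ge\eps^{-2}$ and $2(2rQ)^w\le k-2$. By splitting terms, we may assume that every term of $f$ has exactly $w$ distinct variables.

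\paragraph{Points.} We work in dimension $rQ+1\le k$, with basis vectors $e_0$ and $e_{i,a}$. A final translation moves all points into $[\Delta]^d$, with $\Delta=O(k)$. We identify $u\in U$ with the point $p(u)=\sum_i(-1)^{b_i}e_{i,a_i}$, which has norm $\rho$. The set $C_s$ consists of two kinds of points:
\begin{itemize}
\item $\Lambda\sum_{i\in I}(-1)^{\theta_i\oplus s_{i,a'_i}}e_{i,a'_i}$, for every term $\bigwedge_{i\in I}(y_i=\theta_i)$ of $f$ and every $a'\in[Q]^I$;
\item $\Lambda\big(e_0+\sum_{i<w}(-1)^{b'_i}e_{i,a'_i}\big)$, for every $a'\in[Q]^{w-1}$ and $b'\in\{0,1\}^{w-1}$.
\end{itemize}
There are at most $k-2$ of them, all of norm $\Lambda\sqrt w$. Their inner products with $p(u)$ are integer multiples of $\Lambda$, and at most $\Lambda w$. The value $\Lambda w$ is attained exactly when $y_s(u)$ satisfies a term. The value $\Lambda(w-1)$ is always attained by a point of the second kind. So $\dist(p(u),C_s)$ equals $d_1$ if $f(y_s(u))=1$ and $d_0$ otherwise, where
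\[d_0^2-d_1^2=2\Lambda,\qquad9\rho\le d_1<d_0\le11\rho\sqrt w.\]
It follows that $1-(d_1/d_0)^z\ge\Lambda/d_0^2\ge1/(13w\rho)>15\alpha$. Let $\omega^\pm=\cost(\psi_s^\pm,C_s)$ and $\omega=(\omega^++\omega^-)/2$. All three lie in $[d_1^z/2,d_0^z/2]$, and
\begin{equation}\label{eq:gap}
\omega^--\omega=\omega-\omega^+=\tfrac12(d_0^z-d_1^z)\langle\psi_s,f\circ y_s\rangle>2\alpha d_0^z.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Suppose that a correct algorithm has $S+1\le\eps^2Q^t$. Lemmas~\ref{lem:collide} and~\ref{lem:spec} give some $s$ and two colliding streams with $\|V^\pm/m-\psi_s^\pm\|_1\le2\eps$. We append the same insertions to both streams.

\emph{The common suffix.} Extend $C_s$ to a set of exactly $k-1$ \emph{pins}, by adding the points $-(100\Lambda w+2j)e_0$ for $j=1,2,\dots$. Insert each pin $\lceil3md_0^z/\eps^2\rceil$ times. Then insert $\lceil mG\rceil$ copies of the point $g=-(100\Lambda w+1)e_0$, where $G=\omega-\rho^z/2\in(0,d_0^z]$. This point is at distance $1$ from the nearest pin.

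Call the resulting instances $P^+$ and $P^-$. Both streams have length $k^{O(\alpha^{-2})}$, and the algorithm returns the same solution $Z$ on both. From now on all weights are divided by $m\ge1/\eps$.

\emph{The optima.} Using the pins and $g$ for $P^+$, and the pins and the origin for $P^-$, gives
\begin{equation}\label{eq:opts}
\opt(P^+)\le\omega^++O(\eps)d_0^z,\qquad\opt(P^-)\le\rho^z/2+G+O(\eps)d_0^z=\omega+O(\eps)d_0^z.
\end{equation}
Both optima are at most $d_0^z$, so $Z$ costs at most $2d_0^z$. Hence $Z$ has a center within $\eps$ of every pin. These $k-1$ centers are distinct. Let $o$ be the remaining center, repeating a center if $|Z|<k$. Every $p(u)$ is within $d_0+\eps$ of $Z$, so replacing $V^\pm/m$ by $\psi_s^\pm$ changes the cost of $Z$ by $O(\eps)d_0^z$.

\emph{Case 1: $\|o\|>d_0+\rho$.} Then $\dist(p(u),Z)\ge\dist(p(u),C_s)-\eps$ for all $u$. Therefore $\cost(P^-,Z)\ge\omega^--O(\eps)d_0^z$.

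\emph{Case 2: $\|o\|\le d_0+\rho$.} Then $\dist(g,Z)\ge1-\eps$, so $g$ pays at least $(1-2\eps)G$. We claim that $\cost(\psi_s^+,Z)\ge(1-10\eps)\rho^z/2$.

If $\|o\|>5\rho$, every $p(u)$ is at distance at least $4\rho$ from $Z$, and the claim holds. Otherwise every $p(u)$ is served by $o$, at distance at least $\langle p(u)-o,p(u)\rangle/\rho=\rho-\langle o,p(u)\rangle/\rho$. Under $2\psi_s^+$ each $a_i$ is uniform, so each coordinate of the mean of $p(u)$ has absolute value at most $1/Q$. This mean therefore has norm at most $\rho/\sqrt Q\le\eps\rho$. The average distance to $o$ is thus at least $(1-5\eps)\rho$, and the claim follows by Jensen's inequality.

Altogether, $\cost(P^+,Z)\ge\omega-O(\eps)d_0^z$ in this case.

\emph{Conclusion.} In both cases, \eqref{eq:gap} and \eqref{eq:opts} show that on one of the two instances the cost of $Z$ exceeds the optimum by more than $(2\alpha-O(\eps))d_0^z$. For $c_1$ small enough this is at least $\alpha d_0^z\ge\alpha\,\opt$, a contradiction. Hence $S+1>\eps^2Q^t\ge Q^{t-1}$. Finally, $Q=k^{\Omega(1)}$ and $t=\Omega(\alpha^{-2+\delta})$, with constants depending only on $\delta$.
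\end{proof}

\section{Conclusion}

Deterministic $(1+\alpha)$-approximate clustering under deletions is possible in memory polynomial in $k$ and $d$, and the exponent of $k$ is $\alpha^{-2\pm o(1)}$. We have not closed the gap between $\alpha^{-2+\delta}$ and $\alpha^{-2}\log(1/\alpha)$, nor tried to optimize the polynomial in $d$. The lower bound needs $k\ge\poly(1/\alpha)$ and uses repeated points. We leave open the dependence on $\alpha$ for constant $k$, and the best exponent of $k$ for large constant approximation ratios.

\appendix
\section{Missing Proofs for the Preliminaries (Section~\ref{sec:prelim})}

\begin{proof}[Proof of Lemma~\ref{lem:est}]
A \emph{block} is a $\lceil20/\gamma^2\rceil\times d$ matrix $A$ of $4$-wise independent uniform signs, drawn from an explicit sample space of size $\poly(d/\gamma)$. The variable $Y=\av{Av}^2$ has mean $\|v\|^2$ and variance at most $\gamma^2\|v\|^4/10$~\cite{AMS99}. So $\E Y^2\le3\|v\|^4$, and by Chebyshev's inequality $\av{Av}\in(1\pm\gamma)\|v\|$ with probability at least $9/10$.

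We use the standard expander sampler~\cite[Section 3]{HLW06}. There are explicit regular graphs of constant degree with this property: for any set containing at most a tenth of the vertices, a $J$-vertex walk from a uniform start has at least half of its vertices in the set with probability $2^{-\Omega(J)}$. Put such a graph on the sample space. Let $\pi$ stack the blocks of a walk with an odd number $J=O(\log(1/\delta))$ of vertices. There are $\poly(d/\gamma)\,2^{O(J)}$ walks.

Let $\est$ be the median of $\av{\cdot}$ over the blocks. Then (a) holds. Both $\av{\cdot}$ and the median are $1$-Lipschitz for $\ell_\infty$, which gives (b). Each block of the walk is uniformly distributed, so Jensen's inequality gives the first part of (c). The second part holds because the entries are $\pm1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
Let $B=8(d+1)$. For $i\ge1$, consider the $d+1$ grids of side $B^i$ shifted by $jB^i/(d+1)$ in every coordinate, for $j=0,\dots,d$. In each coordinate their hyperplanes are $8B^{i-1}$ apart. So each coordinate of a point $y$ is at distance less than $4B^{i-1}$ from the hyperplanes of at most one grid. In some grid, $y$ is therefore at distance at least $4B^{i-1}$ from the boundary of its cube. Let $\phi_i(y)$ be the lowest corner of that cube, for the first such grid.

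Set $g_0(x)=x$ and $g_i=\phi_i\circ g_{i-1}$, so that $\|g_i(x)-x\|_\infty\le2B^i$. Let $h_r=g_i$ for the least $i\ge1$ with $B^{i-1}\ge2r$. Then (b) is immediate. Also $B^i\le2B^2r$, which gives (a) since $R=8dB^2$.

For (c), let $\|x-c\|\le2r$. Then $\|g_{i-1}(x)-c\|_\infty\le3B^{i-1}$, so the cube chosen for $g_{i-1}(x)$ has $c$ in its interior. Each grid has at most one such cube.
\end{proof}

\section{Missing Proofs for the Sketch (Sections~\ref{sec:dec} and~\ref{sec:sketch})}

\begin{proof}[Proof of Lemma~\ref{lem:near}]
Consider a depth $t<D$ and let $\ell=\lfloor t/b\rfloor$. A near node of depth $t$ is determined by $\lambda_{\ell+1}(x)$ for some $x$ with $e(x)\le r_\ell=2r_{\ell+1}$. We count these labels for each of the $k$ possible centers $c^*$ of $x$.

If $\ell+1=L$, then $r_\ell=1/4$, and at most one integer point is that close to $c^*$. Otherwise the anchor takes at most $d+1$ values, by Lemma~\ref{lem:coarse}(c).

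For the other two components we compare volumes. In $\R^m$, the grid cubes of side $a$ that meet a ball of radius $a'\sqrt m$ lie in a ball of radius $(a+a')\sqrt m$. That ball has volume at most $(5(a+a'))^m$, so there are at most $(5(1+a'/a))^m$ such cubes. We apply this with $a'/a=2$ for $\pi_1$ and $a'/a=2/\alpha$ for $\pi_2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hash}]
Distinct nodes of depth $t$ have distinct polynomials of degree less than $D$. They therefore share a bucket for fewer than $D$ indices $i$. Since $3MD\le q/2$, for at least $q/2$ indices $v$ shares its bucket with none of the given nodes other than itself. Over these indices, the remaining $W$ points appear in the bucket of $v$ at most $DW$ times in total. So one of these buckets has at most $2DW/q\le\eta W/(3M)$ foreign points. The query chooses the bucket with the fewest.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
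\emph{The threshold.} Let $\tau^*=\beta\,\opt/(KD)$ and fix a depth $t<D$. A far node $v$ has $\val(v)\le\sum_{x\in P_v}e(x)^z$. By \eqref{eq:e}, the far nodes of depth $t$ have total value at most $d\cdot\opt$. Applying Lemma~\ref{lem:hash} to the at most $K$ near nodes gives, for every $v$ of depth $t$,
\[\nval(v)-\val(v)\le d\cdot\opt/(3M)\le\tau^*/2.\]
So every internal node of $T(\tau^*)$ has value greater than $\tau^*/2$. At each depth, at most $2dKD/\beta$ far nodes have such a value, and none do if $\opt=0$. The number of internal nodes is at most $D(K+2dKD/\beta)\le M$. Hence $\tau_\pi\le\tau^*$.

\emph{The phantoms.} Write $\tau=\tau_\pi$. At any depth $t\le D$, the tree $T(\tau)$ has at most $3M$ nodes. The points of $P$ outside these nodes lie in at most $M+1$ leaves of smaller depth, each of value at most $\tau$. Scales do not increase with depth, so Lemma~\ref{lem:hash} gives
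\begin{equation}\label{eq:ph}
|F_v|\,r_v^z\le\eta\tau\qquad\text{for every node }v.
\end{equation}
If $\tau=0$ there are no phantoms, and the root never has any. So let $\tau>0$, and let $v$ be a leaf with parent $u$. Since $u$ was split, \eqref{eq:ph} gives $\val(u)\ge\tau/2$. As $r_u\le2r_v$, it follows that $|F_v|\le8\eta|P_u|$.

By (P1), every $y\in F_v$ is within $Rr_v$ of every $x\in P_u$. Hence $(\dist(y,C)+r_v)^z\le2\dist(x,C)^z+8R^2r_v^z$. Averaging over $x$ and summing over $y$,
\[\sum_{y\in F_v}(\dist(y,C)+r_v)^z\le16\eta\cost(P_u,C)+8R^2\eta\tau.\]
Each point lies in at most $D$ internal nodes, and each of these has two children. The sum over all leaves is therefore at most $32\eta D\cost(P,C)+8R^2\eta(M+1)\tau$. Since $D\le M$ and $\tau\le\opt\le\cost(P,C)$, this is at most $48R^2\eta M\cost(P,C)=\beta\cost(P,C)$.
\end{proof}

\section{Missing Proof for the Coreset (Section~\ref{sec:core})}\label{ap:cell}

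\begin{proof}[Proof of Lemma~\ref{lem:cell}]
Write $X=X_v$ and $r=r_v$. Expectations over $x$ or $y$ are uniform over $X$. Let $\bar\zeta=(\E_y\zeta(y)^2)^{1/2}\ge\alpha$, and
\[g=\min_{c\in C}\E_y\|y-c\|^2=\dist(\mu,C)^2+\sigma^2.\]
We compare $|X|g^{z/2}$ first with $\cost(X,C)$, and then with $\cost(\calS_v,C)$.

\textbf{Points of a leaf are almost equidistant from the centers.} Let $x,y\in X$ and $c\in C$. We always have $\|x-y\|\le Rr$. If $\zeta(x),\zeta(y)\le1$, then neither point is a phantom, and (P2) with Lemma~\ref{lem:est}(b) gives $\frac12\|y-c\|\le\frac32\|x-c\|+r$. The same reasoning applies to $\pi_2$. Thus
\begin{align}
\|y-c\|&\le3\|x-c\|+2r&&\text{if }\zeta(x),\zeta(y)\le1,\label{eq:t1}\\
\|y-c\|&\le(1+4\alpha)\|x-c\|+2\alpha r&&\text{if }\zeta(x)=\zeta(y)=\alpha.\label{eq:t2}
\end{align}
If some $x_0\in X$ has $\zeta(x_0)\le1$, let $\varrho=\dist(x_0,C)+r$. Otherwise let $\varrho=r$. By \eqref{eq:t1} and the diameter bound,
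\begin{equation}\label{eq:rho}
\dist(x,C)+r\le3\varrho\ \text{ if }\zeta(x)\le1,\qquad\varrho\le3(1+\zeta(y))(\dist(y,C)+r)\ \text{ for all }y\in X.
\end{equation}
Now let $c$ be the center nearest to $x$. For all $y\in X$,
\[\|y-c\|\le\dist(x,C)+12\max\{\zeta(x),\zeta(y)\}\,\varrho.\]
This follows from the diameter bound, from \eqref{eq:t1} or from \eqref{eq:t2}, according to whether the maximum is $R$, $1$ or $\alpha$. In the last two cases we also use the first part of \eqref{eq:rho}.

\textbf{Comparing with the true cost.} Minkowski's inequality over $y$ gives $\sqrt g\le\dist(x,C)+12(\zeta(x)+\bar\zeta)\varrho$. Averaging over $x$,
\[\sqrt g\le\E_x\dist(x,C)+24\bar\zeta\varrho.\]
For $z=1$, use $\bar\zeta\le\bar\zeta^2/\alpha$. For $z=2$, use $(a+b)^2\le(1+\alpha)a^2+(1+1/\alpha)b^2$ and Jensen's inequality. In both cases $|X|g^{z/2}\le(1+\alpha)\cost(X,C)+O(1/\alpha)\sum_y\zeta(y)^2\varrho^z$. With the second part of \eqref{eq:rho}, this yields
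\begin{equation}\label{eq:g}
\cost(X,C)\le|X|g^{z/2}\le(1+\alpha)\cost(X,C)+O(1/\alpha)\sum_{y\in X}\xi(y)(\dist(y,C)+r)^z,
\end{equation}
where the left inequality is Jensen's, as $z\le2$.

\textbf{Comparing with the summary when $d\ge m_0$.} For a center $c$, let $G_c=\|\mu-c\|^2+\sigma^2\ge g$. Then $\|\mu+\sigma u-c\|^2=G_c+2\sigma\langle u,\mu-c\rangle$. Its average over $u$ is $G_c$, so the average of $\dist(\mu+\sigma u,C)^z$ is at most $g^{z/2}$.

By Hoeffding's inequality and a union bound, $|\langle u,\mu-c\rangle|\le\alpha\|\mu-c\|$ holds for all $c\in C$, except for a fraction $2ke^{-\alpha^2m_0/2}\le\alpha$ of the vectors $u$. When it holds, $\|\mu+\sigma u-c\|^2\ge(1-\alpha)G_c$, because $2\sigma\|\mu-c\|\le G_c$. Hence
\begin{equation}\label{eq:cube}
(1-\alpha)^2|X|g^{z/2}\le\cost(\calS_v,C)\le|X|g^{z/2}.
\end{equation}
Together with \eqref{eq:g}, this proves the lemma in this case.

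\textbf{Comparing with the summary when $d<m_0$.} Here (P2) says that any two points of $P_v$ are within $\alpha r$ of each other. So $\|x-y\|\le\max\{\zeta(x),\zeta(y)\}\,r$ for all $x,y\in X$. This gives $\sigma^2=\frac12\E_{x,y}\|x-y\|^2\le\bar\zeta^2r^2$, and therefore $|X|\sigma^z\le\alpha^{-1}\sum_y\xi(y)r^z$. Since $g^{z/2}-\sigma^z\le\dist(\mu,C)^z\le g^{z/2}$, the lemma again follows from \eqref{eq:g}.
\end{proof}

\section{Missing Proofs for the Lower Bound (Section~\ref{sec:lb})}

We first show that a large subset of the cube is thin in only a few directions. This is a quantitative form of Odlyzko's observation~\cite{Odl88} that a subspace of codimension $j$ contains at most $2^{N-j}$ vertices of the cube. We write $\Pi_E$ for the orthogonal projection on $E$.

\begin{lemma}\label{lem:thin}
Let $A\subseteq\{0,1\}^N$ with $|A|\ge2^{N-S}$. There is a subspace $E$ of dimension at most $S+1$ such that, for every $\psi$ with $\|\psi\|\le1$, there are random vectors $x,x'\in A$ with $\E[x-x']=(\psi-\Pi_E\psi)/(9N^3)$.
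\end{lemma}
\begin{proof}
Let $\bar x$ and $\Sigma$ be the mean and covariance of the uniform distribution on $A$, and let $\lambda=1/(9N^2)$. Let $E$ be spanned by the eigenvectors of $\Sigma$ with eigenvalue less than $\lambda$, and let $j=\dim E$. By Markov's inequality, a subset $A'$ containing at least half of $A$ satisfies $\|\Pi_E(x-\bar x)\|^2\le2N\lambda$.

Write a basis of $E$ as the rows of a matrix, and choose a set $J$ of $j$ columns whose determinant has maximum absolute value. By Cramer's rule, $E$ has a basis $(b_i)_{i\in J}$ that is the identity on $J$ and has all entries in $[-1,1]$. If $x,x'\in A'$ agree outside $J$, then for every $i\in J$,
\[|x_i-x'_i|=|\langle b_i,\Pi_E(x-x')\rangle|\le\sqrt N\cdot2\sqrt{2N\lambda}<1,\]
so $x=x'$. Thus $2^{N-S-1}\le|A'|\le2^{N-j}$, and $j\le S+1$.

Let $g\in E^\perp$ solve $\Sigma g=(\psi-\Pi_E\psi)/(9N^3)$. Then $\|g\|\le1/(9N^3\lambda)=1/N$, so $|\langle g,x-\bar x\rangle|\le1$ on the cube. Draw $x\in A$ with probability $(1+\langle g,x-\bar x\rangle)/|A|$, and draw $x'$ uniformly from $A$. Their means are $\bar x+\Sigma g$ and $\bar x$.
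\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:collide}]
A \emph{batch} $x\in\{0,1\}^U$ inserts the points of its support in a fixed order. Let $\sigma_0$ be the initial state. For $i=1,\dots,T$, let $\sigma_i$ be the state reached from $\sigma_{i-1}$ by the largest number of batches, and let $A_i$ be the set of those batches. Then $|A_i|\ge2^{N-S}$, and Lemma~\ref{lem:thin} gives subspaces $E_i$. None of these objects depends on $\psi$.

Applying the hypothesis to an orthonormal basis of $E_i$ gives
\[\E\|\Pi_{E_i}\psi\|_1\le\sqrt{N\,\E\|\Pi_{E_i}\psi\|^2}\le\sqrt{\kappa(S+1)}.\]
Fix a value of $\psi$ with $\frac1T\sum_i\|\Pi_{E_i}\psi\|_1\le\sqrt{\kappa(S+1)}$. Draw $x_i,x'_i\in A_i$ as in Lemma~\ref{lem:thin}, independently for each $i$, and let $V=\sum_i(x_i-x'_i)$. Then $\E V/m=\psi-\frac1T\sum_i\Pi_{E_i}\psi$. Each coordinate of $V$ has variance at most $T$, so some outcome satisfies $\|V-\E V\|_1\le N\sqrt T\le\eps m$. For this outcome, $\|V/m-\psi\|_1\le\sqrt{\kappa(S+1)}+\eps$.

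The first stream inserts the batches $x_1,\dots,x_T$, and the second inserts $x'_1,\dots,x'_T$. Both reach the state $\sigma_T$. Both then delete, in the same order, the coordinatewise minimum of $\sum_ix_i$ and $\sum_ix'_i$. These deletions are valid in both streams, and they leave the positive part $V^+$ and the negative part $V^-$ of $V$ respectively. We conclude with the identity $|a^+-b^+|+|a^--b^-|=|a-b|$ for real $a,b$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spec}]
Write $\chi(y)=\sum_{|J|\ge t}\hat\chi(J)(-1)^{\sum_{i\in J}y_i}$, where $|\hat\chi(J)|\le2^{-r}$. For $J\subseteq[r]$ and $a'\in[Q]^J$, let $\varphi_{J,a'}(u)=\mathbf 1[a_J=a']\prod_{i\in J}(-1)^{b_i}$. These functions on $U$ are pairwise orthogonal, with $\|\varphi_{J,a'}\|^2=NQ^{-|J|}$. Moreover,
\[\psi_s=Q^{-r}\sum_{|J|\ge t}\ \sum_{a'\in[Q]^J}\hat\chi(J)\,(-1)^{\sum_{i\in J}s_{i,a'_i}}\,\varphi_{J,a'}.\]
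The signs in this sum are distinct characters of $s$, so they are orthonormal. By Bessel's inequality,
\[\E\langle\psi_s,g\rangle^2=Q^{-2r}\sum_{|J|\ge t}\sum_{a'}\hat\chi(J)^2\langle\varphi_{J,a'},g\rangle^2\le N^{-2}\cdot NQ^{-t}\|g\|^2.\qedhere\]
\end{proof}

\end{document}
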